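\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\be}{\mathbf{e}}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\inter}{int}

\title{Undecidability of Planar Stabilization and\\ the Complexity of the Joint Spectral Radius}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We prove that no algorithm decides whether a discrete-time linear system with two states and one input can be stabilized by feedback under arbitrary switching. The data are rational, the number of modes is fixed, and neither the state nor the input is constrained. If a stability margin is promised, the problem becomes decidable, but it is EXPTIME-complete in the same planar setting. Every algorithm for it therefore needs exponential time, with no complexity assumption. The corresponding analysis problem is the approximation of the joint spectral radius. We show that it is PSPACE-complete, already for a fixed number of $3\times3$ matrices. As a consequence, no computable function bounds the size of the path-complete graphs needed for controller design, even in the plane.
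\end{abstract}

\section{Introduction}

Given pairs of matrices $(A_i,B_i)$, $i=1,\ldots,m$, called \emph{modes}, consider the switched system
\begin{equation}\label{eq:sys}
x_{k+1}=A_{\sigma(k)}x_k+B_{\sigma(k)}u_k,\qquad x_k\in\mathbb R^n .
\end{equation}
The switching signal $\sigma$ is arbitrary, and the input $u_k$ must be chosen before $\sigma(k)$ is revealed. The \emph{synthesis} problem asks whether some feedback stabilizes \eqref{eq:sys}. When all $B_i$ vanish it reduces to the \emph{analysis} problem, which asks whether the joint spectral radius (JSR)
\[
\rho=\lim_{k\to\infty}\max_{i_1,\ldots,i_k}\|A_{i_k}\cdots A_{i_1}\|^{1/k}
\]
is less than one.

Ahmadi, Jungers, Parrilo and Roozbehani~\cite{AJPR} showed that every path-complete graph gives a semidefinite program that bounds $\rho$ from above. They also showed that a graph with $m^{l-1}$ nodes is accurate within a factor $n^{1/(2l)}$, and they asked how much of this theory extends to controller design. Graph-based synthesis conditions are developed in~\cite{DLJJ,NBBJ}. The hierarchy of Alves Lima, Della Rossa and Girard~\cite{LDG} is asymptotically exact, as are the older polyhedral methods~\cite{Blanchini}. Path-dependent controllers~\cite{LeeDullerud} play a similar role when modes are observed. Thus stabilizability can always be confirmed by a large enough computation, and one would like to know how large.

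The classical lower bounds concern analysis. Tsitsiklis and Blondel~\cite{TB} proved that approximating the JSR is NP-hard, using matrices whose size grows with the instance. The non-strict inequality $\rho\le1$ is undecidable~\cite{BT}, even in a fixed but large dimension~\cite{BC}. In low dimension, undecidability is known when the dynamics can branch on the state. Examples are discontinuous piecewise affine maps of the plane~\cite{BBKPT} and constrained predictive controllers with three states and six inputs~\cite{Lofberg}. Undecidability is also known for games in which the stabilizing player chooses from a finite set of matrices~\cite{Asarin}. System \eqref{eq:sys} has none of these features. It is linear in the state and the input, and stabilizing strategies can be superposed.

\subsection{Contributions and organization}

We address three questions. (i) Is synthesis decidable, at least for the smallest systems? (ii) What does it cost when a stability margin is guaranteed? (iii) How does this cost compare with that of approximating the JSR?

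Section~\ref{sec:prelim} fixes the definitions and proves the upper bounds. Section~\ref{sec:undec} answers (i): stabilizability is undecidable for $n=2$ and a scalar input (Theorem~\ref{thm:undec}). Neither dimension can be lowered, since the case $n=1$ is a linear program. Section~\ref{sec:games} shows how nearly isometric systems simulate games with exponentially long plays. Section~\ref{sec:complexity} uses this to answer (ii) and (iii). Synthesis with a margin is EXPTIME-complete for $n=2$ (Theorem~\ref{thm:exp}), and approximating the JSR is PSPACE-complete for $n=3$ (Theorem~\ref{thm:pspace}). These three theorems hold with a fixed number of modes. Section~\ref{sec:conclusions} lists what remains open.

The planar results rest on one observation. An input chosen before the mode can shift growth from one possible successor state to another, but it may be unable to reduce both. It then acts like a coin toss. One outcome continues a computation, while the other checks a claim about the memory and is free to destroy it. A single coordinate then suffices as memory.

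Several ingredients are borrowed. Storing counters as exponents goes back to Minsky~\cite{Minsky}, and checking counter computations by random tests to Freivalds~\cite{Freivalds} and to Condon and Lipton~\cite{CL}. Theorem~\ref{thm:exp} uses the interactive proofs of Goldwasser, Kalai and Rothblum~\cite{GKR}.

\section{Stabilizability and stability margins}\label{sec:prelim}

Norms are Euclidean, and rational numbers are written in binary.

\begin{definition}
A \emph{controller} selects $u_k$ as a function of $x_0$ and $\sigma(0),\ldots,\sigma(k-1)$. System \eqref{eq:sys} is \emph{$(M,\varepsilon)$-stabilizable} if some controller guarantees $\|x_k\|\le M(1-\varepsilon)^k\|x_0\|$ for all $x_0$, $\sigma$ and $k$. It is \emph{stabilizable} if this holds for some $M\ge1$ and $\varepsilon\in(0,1)$. It is \emph{strongly unstabilizable} if there is an $x_0$ from which, for every controller, some switching signal prevents $x_k\to0$.
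\end{definition}

\begin{definition}
In the \emph{synthesis margin problem} we are given rational modes and rational numbers $M,\varepsilon$. We are promised that \eqref{eq:sys} is either $(M,\varepsilon)$-stabilizable or not stabilizable, and must decide which. In the \emph{JSR margin problem} we are given rational $A_1,\ldots,A_m$ and $\varepsilon$. We are promised that $\rho\le1-\varepsilon$ or $\rho\ge1$, and must decide which.
\end{definition}

By scaling and bisection, the second problem is polynomially equivalent to computing $\rho$ within a prescribed error. The next proposition is a quantitative form of the polyhedral method of~\cite{Blanchini,GC}.

\begin{proposition}\label{prop:inexp}
The synthesis margin problem is in EXPTIME. For fixed $n$, instances of size $L$ can be solved in time $2^{O(L)}$.
\end{proposition}

\begin{proof}
Let $\delta=\varepsilon/(2Mn)$, and start with the grid $Y=\delta\mathbb Z^n\cap[-1,1]^n$. Delete a point $y$ whenever no $u$ satisfies
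\begin{equation}\label{eq:grid}
A_iy+B_iu\in(1-\varepsilon/2)\conv Y\qquad\text{for all }i .
\end{equation}
When no deletion is possible, accept if $0\in\inter\conv Y$. Each test is a linear program, and the grid has at most $(4Mn/\varepsilon+1)^n$ points. This gives the time bounds.

Suppose that the algorithm accepts. Triangulate the boundary of $\conv Y$, and extend the inputs of \eqref{eq:grid} linearly to the cone over each simplex. Under this feedback the gauge of $\conv Y$ contracts by $1-\varepsilon/2$ at every step, so the system is stabilizable.

Conversely, suppose that the system is $(M,\varepsilon)$-stabilizable. Let $K$ be the set of initial states from which some controller guarantees $\|x_k\|\le(1-\varepsilon)^k$. It is convex, and it lies between the balls of radii $1/M$ and $1$. Each $x\in K$ has an input with $A_ix+B_iu\in(1-\varepsilon)K$ for all $i$. Let $Y_0$ be the set of grid points in $K$. A point of $(1-\varepsilon/2)K$ is a convex combination of grid points at distance at most $\varepsilon/(2M)$, and these lie in $K$. Hence $\conv Y_0\supset(1-\varepsilon/2)K$. Since $1-\varepsilon\le(1-\varepsilon/2)^2$, no point of $Y_0$ is ever deleted, and the algorithm accepts.
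\end{proof}

\begin{remark}\label{rmk:static}
The proof shows that a stabilizable system has a static piecewise linear feedback; see also~\cite{LDG2}. By convexity, this feedback also works when $(A,B)$ varies in the convex hull of the modes. In our reductions every system is either stabilizable or strongly unstabilizable. The lower bounds below therefore hold for static controllers, for controllers with memory, and for time-varying polytopic uncertainty.
\end{remark}

\begin{proposition}\label{prop:inpspace}
The JSR margin problem is in PSPACE.
\end{proposition}

\begin{proof}
We use the lifting of~\cite{BN,PJ}. Choose an even $d=O(\varepsilon^{-1}\log 4m)$ with $m(1-\varepsilon)^d\le1/4$. Let $S$ be the matrix, in the monomial basis, of the map $\phi\mapsto\sum_i\phi\circ A_i$ on forms of degree $d$. Its order is $D\le(d+1)^n$. The form $S^k\phi$ is the sum of $\phi\circ A$ over all $m^k$ products $A$ of length $k$. So the spectral radius of $S$ is at most $m\rho^d$, and the choice $\phi(x)=\|x\|^d$ shows that it is at least $\rho^d$. By the promise, it is at least $1$ or at most $1/4$.

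In the first case every power $S^k$ has an entry of modulus at least $1/D$. In the second case the Schur form gives
\[
\|S^k\|\le\sum_{j<D}\binom kj\|S\|_F^j\,4^{j-k}\le(1+4k\|S\|_F)^D\,4^{-k}.
\]
This is below $1/D$ for some $k$ polynomial in $D$ and $\log(2+\|S\|_F)$, hence exponential in the input size.

It remains to compute $S^k$. The entries of $S$ are sums of coefficients of products of $d$ linear forms, and multiplication by a linear form is an explicit matrix. After clearing denominators, we thus need only iterated products of integer matrices whose number, order and bit length are exponential. Such products can be computed in space polylogarithmic in their input length~\cite{Borodin,Cook}, which here is polynomial space.
\end{proof}

\section{Undecidability in the plane}\label{sec:undec}

\begin{theorem}\label{thm:undec}
There is an integer $m$ for which the following problem is undecidable: given rational matrices $A_i\in\mathbb Q^{2\times2}$ and $B_i\in\mathbb Q^{2\times1}$, $i=1,\ldots,m$, is \eqref{eq:sys} stabilizable? The problem is complete for the recursively enumerable sets.
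\end{theorem}

Fix a machine with two counters $y_1,y_2$ whose halting problem from $(y_1,y_2)=(N,0)$ is complete for the recursively enumerable sets~\cite{Minsky}. Each instruction $r$ is of one of three kinds:
\begin{itemize}
\item increment $y_i$ and go to $r'$;
\item if $y_i=0$ go to $r'$, and otherwise decrement $y_i$ and go to $r''$;
\item halt.
\end{itemize}
We build a system that is stabilizable if the machine halts, and strongly unstabilizable if it does not. The instruction is stored as the choice of a short parabolic arc in the plane, and the counters as a position on that arc.

\subsection{A labeled graph}

Let $g,\alpha_1,\alpha_2\in(1,3/2)$ be multiplicatively independent rational numbers, and let $\kappa$ be a large integer. They are chosen in Lemma~\ref{lem:param}. We define a directed graph with \emph{branch}, \emph{claim} and \emph{audit} nodes.

There are three audit nodes $c_0,c_1,c_2$, and the only edges that leave them are loops. The loops have labels $g,\alpha_1,\alpha_2$ at $c_0$, labels $g,\alpha_2$ at $c_1$, and labels $g,\alpha_1$ at $c_2$.

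Each instruction $r$ has a node $[r]$. For a halt, $[r]$ is a branch node with no outgoing edge. For an increment, it is a claim node. For a conditional, it is a branch node with edges of label $1$ to two further claim nodes $[r,0]$ and $[r,+]$. Each claim node has a \emph{down} edge, with label less than $1$, and an \emph{up} edge, with label greater than $1$:
\[
\begin{array}{l|l|l|l}
\text{node}&\text{claim}&\text{down edge}&\text{up edge}\\\hline
[r],\text{ incrementing }y_i&\text{none}&g^{-\kappa}\alpha_i^{-1}\text{ to }[r']&g\text{ to }c_0\\
{[r,0]}&y_i=0&g^{-\kappa}\text{ to }[r']&g\text{ to }c_i\\
{[r,+]}&y_i\ge1&g^{-\kappa}\alpha_i\text{ to }[r'']&\alpha_i\text{ to }c_0
\end{array}
\]

An edge from $q$ to $q'$ with label $a$ \emph{leads} from the pair $(q,\xi)$ to the pair $(q',a\xi)$. Counter values $y_1,y_2\ge0$ are encoded by any of the numbers
\[
\xi=\tfrac14\,g^{-t}\alpha_1^{-y_1}\alpha_2^{-y_2},\qquad t=1,2,\ldots.
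\]
The initial pair $(q_0,\xi_0)$ consists of the node of the first instruction and $\xi_0=\frac14g^{-1}\alpha_1^{-N}$.

A pair $(c,\xi)$ at an audit node \emph{passes} if some sequence of loops, possibly empty, leads from it to $(c,1/4)$. By multiplicative independence, the up edge of a claim node leads from an encoding to a passing pair exactly when the claim is true. In that case the down edge leads to an encoding of the next configuration.

\subsection{The switched system}

Number the nodes $q=1,2,\ldots$. Choose rational unit vectors $v_q$ whose angles increase with $q$ and lie in $[0,\pi/4]$. Let $\tau_q$ be $v_q$ rotated by $+\pi/2$, and put $\Pi=\conv\{\pm v_q\}$. Let $\beta,\delta,\theta$ be small positive rationals. Put $\delta_q=\delta^3$ at branch nodes, $\delta_q=\delta^2$ at claim nodes, and $\delta_q=\delta$ at audit nodes.

Each node $q$ has coordinates $[s,e]_q=s\,v_q+(e/\delta_q)\tau_q$ on the plane. For a state $x=[s,e]_q$ and an input $u$, we write
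\[
z=\beta(2^qs-u),\qquad \nu=s-z .
\]
These are linear forms in $(x,u)$ that depend on $q$. For a given state, choosing $u$ is the same as choosing $z$ or $\nu$. Define points $P_q(\xi)$ and vectors $n_q(\xi)$ by
\[
P_q(\xi)=[\,1-\theta\xi,\ \theta\xi(1-\xi)\,]_q,\qquad
\ip{n_q(\xi)}{x}=\frac{(1-2\xi)s+e}{w(\xi)},\qquad w(\xi)=1-2\xi+\theta\xi^2 .
\]
We use $n_q(\xi)$ only for $0\le\xi\le1/4$, where $w\ge1/2$. Put $f=P_{q_0}(\xi_0)$.

The system has the following modes, each \emph{attached} to a node $q$. Every mode acts on the whole plane, and the switching signal may select it at any time.
\begin{itemize}
\item For each edge from $q$ to $q'$ with label $a$, the mode
\begin{equation}\label{eq:mode}
x\mapsto x'=[\,s+(a-1)z,\ \ a^2e+a(a-1)z\,]_{q'} .
\end{equation}
\item For each audit node $q$, the \emph{restart} mode $x\mapsto\nu f$ and the \emph{stop} mode $x\mapsto\ip{n_q(1/4)}{x}f$.
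\end{itemize}
All modes are linear in $(x,u)$ with rational coefficients. Their number is fixed, and only $f$ depends on $N$. At a point $P_q(\xi)$, we call the input with $\nu=1$ at $q$ the \emph{nominal} input.

\begin{lemma}\label{lem:ident}
With the nominal input, the mode \eqref{eq:mode} sends $P_q(\xi)$ to $P_{q'}(a\xi)$. Moreover,
\begin{equation}\label{eq:tangent}
\ip{n_q(\xi)}{P_q(\xi')}=1-\theta(\xi-\xi')^2/w(\xi).
\end{equation}
If $\xi$ and $a\xi$ lie in $[0,1/4]$, then for all $x$ and $u$,
\begin{equation}\label{eq:dual}
\ip{n_{q'}(a\xi)}{x'}=\ip{n_q(\xi)}{x}+\mu\bigl(\nu-\ip{n_q(\xi)}{x}\bigr),
\end{equation}
where $\mu=(1-a)(1+a-2a\xi)/w(a\xi)$ has the sign of $1-a$.
\end{lemma}

\begin{proof}
The nominal input gives $z=-\theta\xi$, and the first two statements follow by substitution. For the last one, write $x'=[s',e']_{q'}$ and substitute $z=s-\nu$ to get
\[
(1-2a\xi)s'+e'=a^2\bigl((1-2\xi)s+e\bigr)+(1-a)(1+a-2a\xi)\nu .
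\]
Divide by $w(a\xi)$ and use $w(a\xi)-a^2w(\xi)=(1-a)(1+a-2a\xi)$.
\end{proof}

The next lemma ensures that a mode applied at the wrong arc is harmless.

\begin{lemma}\label{lem:param}
The parameters can be chosen, independently of $N$, so that the following hold for all $\xi\in[0,2/3]$.
\begin{enumerate}
\item[(a)] If $q\ne q'$, every mode attached to $q$ sends $P_{q'}(\xi)$, with its nominal input, into $\inter\Pi$.
\item[(b)] The mode of a down edge at $q$ sends $P_q(\xi)$, with $\nu=0$, into $\inter\Pi$.
\item[(c)] Take two loops, possibly equal, at an audit node $c$. Apply the first to $v_c$ with $z=\eta$, and the second to the result with $z=-g^2\eta$. For all small $\eta>0$, the final point lies in $\inter\Pi$.
\end{enumerate}
\end{lemma}

\begin{proof}
We choose $\theta$ last. As $\theta\to0$, the point $P_{q'}(\xi)$ tends to $v_{q'}$, its nominal input tends to $2^{q'}$, and $f$ tends to $v_{q_0}$. The convergence is uniform in $\xi$ and $N$. So it suffices to check (a) and (b) in the limit $\theta=0$. We use repeatedly that $\lambda v_q\in\inter\Pi$ for $|\lambda|<1$. We also use that the directions pointing from a point of $\Pi$ into $\inter\Pi$ form an open cone.

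Let $q\ne q'$, $x=v_{q'}$ and $u=2^{q'}$. Compute $s,z,\nu$ at the node $q$, and put $\omega=\ip{\tau_q}{x}$, so that $e=\delta_q\omega$. Then $0.7<s<1$, and $\omega$ has the sign of $q'-q$. The number $z=\beta(2^qs-2^{q'})$ has the opposite sign.

\emph{Choice of $\beta$.} Take $\beta$ so small that $0<\nu<1$ for all $q\ne q'$. This gives (a) for the restart modes.

\emph{Choice of $\delta$.} A stop mode sends $x$ to $(s+2\delta\omega)v_{q_0}$. An edge of label $1$ to a node $q''$ sends $x$ to $s\,v_{q''}+\delta\omega\,\tau_{q''}$. For small $\delta$ these points lie in $\inter\Pi$. We require the second inclusion for every node $q''$. A loop of label $a$ sends $x$ to $x+(a-1)\Delta(a)$, where
\[
\Delta(a)=z\,v_q+\bigl((a+1)\omega+az/\delta\bigr)\tau_q .
\]
As $\delta\to0$ we have $\delta\Delta(1)\to z\tau_q$. This is a positive multiple of $-\omega\tau_q=s\,v_q-x$, which points from $x$ into $\inter\Pi$. Fix $\delta$ so small that $\Delta(1)$ does too.

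\emph{Choice of $g$.} For all $a>1$ close enough to $1$, a loop of label $a$ now satisfies (a). So does an up edge of label $a$ from a claim node to an audit node $c$, since its image tends to $s\,v_c+\delta\omega\,\tau_c$ as $a\to1$. Fix $g>1$ with $g^2<3/2$ such that both statements hold for all $a\in(1,g^2]$.

\emph{Choice of $\alpha_1,\alpha_2$.} The final point in (c) has the form $v_c+\eta\Delta'$, where $\Delta'$ depends continuously on the two labels. If both labels equal $g$, then \eqref{eq:mode} gives $\Delta'=-(g-1)(g^2-1)v_c$, which points into $\inter\Pi$. So (c) holds whenever $\alpha_1,\alpha_2$ are close enough to $g$. To make the three numbers multiplicatively independent, take $\alpha_i=gp_i/(p_i-1)$ with large primes $p_1<p_2$.

\emph{Choice of $\kappa$.} As $a\to0$, the image \eqref{eq:mode} tends to $\nu$ times the unit vector of the target node. Here $0<\nu<1$ in (a) and $\nu=0$ in (b). So both statements hold for the down edges when $\kappa$ is large.
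\end{proof}

\subsection{An invariant body and its tight points}

Let $K=\conv\{\pm P_q(\xi):q\text{ a node},\ 0\le\xi\le2/3\}$. This compact set contains $\Pi$, because $P_q(0)=v_q$.

\begin{lemma}\label{lem:body}
The point $P_q(\xi)$ lies in $\inter K$ for $2/3<\xi<1$. For $x=P_q(\xi)$ with $0\le\xi\le2/3$, the following hold.
\begin{enumerate}
\item[(i)] With the nominal input, every mode sends $x$ into $K$.
\item[(ii)] If $\nu$ is slightly below $1$, any down edge or restart attached to $q$ sends $x$ into $\inter K$.
\item[(iii)] If $\xi>0$ and $\nu$ is slightly above $1$, any up edge or loop attached to $q$ sends $x$ into $\inter K$.
\end{enumerate}
\end{lemma}

\begin{proof}
The points $[s,0]_q$ with $|s|<1$ are interior to $K$. For $2/3<\xi<1$, the ray from $P_q(2/3)$ through $P_q(\xi)$ continues to such a point, with $s=1-O(\theta)$. This proves the first statement.

All labels are less than $3/2$, so $a\xi<1$. Part (i) now follows from Lemma~\ref{lem:ident} and Lemma~\ref{lem:param}(a). In (ii), the image is affine in $\nu$, lies in $K$ for $\nu=1$, and lies in $\inter K$ for $\nu=0$. In (iii), the nominal image $P_{q'}(a\xi)$ has $e>0$. Increasing $\nu$ moves it in the direction $(s,e)=-(1,a)$, towards a point $[1-O(\theta),0]_{q'}$ of $\inter K$.
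\end{proof}

Let $V_0$ be the norm with unit ball $K$, and define
\[
V_{k+1}(x)=\inf_u\max_iV_k(A_ix+B_iu).
\]
These functions are seminorms. Lemma~\ref{lem:body}(i) and convexity give $V_1\le V_0$, so the sequence decreases to a seminorm $V$. It satisfies $V\le1$ on $K$, $V<1$ on $\inter K$, and
\begin{equation}\label{eq:bellman}
V(x)\le\max_iV(A_ix+B_iu)\qquad\text{for all }x\text{ and }u .
\end{equation}
Call a pair $(q,\xi)$ with $0\le\xi<1$ \emph{tight} if $V(P_q(\xi))=1$. By Lemma~\ref{lem:body}, tight pairs have $\xi\le2/3$.

\begin{lemma}\label{lem:tight}
Let $(q,\xi)$ be tight.
\begin{enumerate}
\item[(1)] If $q$ is a branch node, one of its edges leads to a tight pair.
\item[(2)] If $q$ is a claim node, its up edge leads to a tight pair. If $\xi>0$, so does its down edge.
\item[(3)] If $q$ is an audit node, then $V(f)=1$. If $\xi>0$, then $(q,\xi)$ passes.
\end{enumerate}
\end{lemma}

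\begin{proof}
Let $x=P_q(\xi)$. For $\nu$ near $1$, the modes attached to other nodes send $x$ into $\inter K$. By \eqref{eq:bellman}, for each such $\nu$ some mode attached to $q$ must produce a point with $V\ge1$. Taking $\nu=1$ gives (1).

For (2), suppose that the up edge does not lead to a tight pair. By continuity and Lemma~\ref{lem:body}(ii), both images have $V<1$ when $\nu$ is slightly below $1$, which is impossible. For the down edge, take $\nu$ slightly above $1$ and use Lemma~\ref{lem:body}(iii).

For (3), suppose that $V(f)<1$. Then the restart and stop modes give $V<1$ for all states and inputs near $x$ and its nominal input. If $\xi>0$, take $\nu$ slightly above $1$. The loops then give $V<1$ too, a contradiction.

If $\xi=0$, then $x=v_q$, and we use two steps. Apply $z=\eta$, and if the selected mode is a loop, apply $z=-g^2\eta$ next. At both steps the state and the input are within $O(\eta)$ of $x$ and its nominal input. So for small $\eta$, every mode other than a loop at $q$ gives $V<1$. Two successive loops give $V<1$ by Lemma~\ref{lem:param}(c). Applying \eqref{eq:bellman} twice yields $V(x)<1$, again a contradiction. Hence $V(f)=1$.

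Finally, let $\xi>0$ and $\xi\ne1/4$. The stop mode gives $V<1$ by \eqref{eq:tangent}, and the restart gives $V<1$ for $\nu$ slightly below $1$. So some loop leads to a tight pair. All loop labels exceed $1$, and tight pairs have $\xi\le2/3$. Repeating the argument must therefore bring us to $(q,1/4)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:undec}]
\emph{Suppose that the machine halts.} We first show that $V(f)<1$. Consider a tight pair that encodes a configuration of the machine. By Lemma~\ref{lem:tight}(1), its instruction is not a halt, and the pair is, or leads to, a tight pair at a claim node. By (2) and (3), the up edge of that node leads to a passing pair, so the claim is true. By (2), the down edge leads to a tight pair, which encodes the next configuration. Thus, if $(q_0,\xi_0)$ were tight, the run would be infinite.

Since $V(f)<1$, part (3) shows that no pair at an audit node is tight. By (2) the same is true at claim nodes, and then by (1) at branch nodes. Hence $V<1$ on $K$. By Dini's theorem, $V_k<1$ on $K$ for some $k$, and therefore also on some polytope $K'\supset K$. For some $\lambda<1$, each vertex of $K'$ can be steered into $\lambda K\subset\lambda K'$ in $k$ steps, whatever the modes. Superpose these finitely many strategies and repeat every $k$ steps. This stabilizes the system.

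\emph{Suppose that the machine does not halt.} Call a pair \emph{honest} if it passes, or if it occurs along the infinite run from $(q_0,\xi_0)$ through true claims. Honest pairs have $0<\xi\le1/4$. Start at $x_0=f$ with the pair $(q_0,\xi_0)$. We choose the modes so as to maintain an honest pair $(q,\xi)$ for which
\[
h=\ip{n_q(\xi)}{x}\ge1 .
\]
Initially $h=1$. Once the controller has chosen $u$, compute $\nu$ at the node $q$ and proceed as follows.
\begin{itemize}
\item At a branch node, take the edge to the true claim.
\item At a claim node, take the down edge if $\nu\ge h$, and the up edge otherwise.
\item At an audit node, stop if $\xi=1/4$. If not, restart if $\nu\ge h$, and otherwise take a loop to a passing pair.
\end{itemize}
After a stop or a restart, the pair becomes $(q_0,\xi_0)$, and the new value of $h$ is $h$ or $\nu$, respectively. After an edge, \eqref{eq:dual} shows that $h$ does not decrease. So $h\ge1$ forever. The vectors $n_q(\xi)$ are bounded, and hence $x_k\not\to0$.

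The system is thus stabilizable exactly when the machine halts. Finally, stabilizability is recursively enumerable: run the algorithm of Proposition~\ref{prop:inexp} with $M=1/\varepsilon=2,3,\ldots$ until it accepts.
\end{proof}

\begin{corollary}\label{cor:nobound}
Consider a hierarchy of uniformly decidable sufficient conditions for stabilizability, such that every stabilizable system satisfies one of them. The first successful level is not bounded by any computable function of the input size, even for planar single-input systems.
\end{corollary}

\begin{proof}
Such a bound would decide the problem of Theorem~\ref{thm:undec}.
\end{proof}

In particular, no analogue of the guarantees of~\cite{AJPR} can tell us which graph suffices to settle stabilizability. Observing the mode does not remove the difficulty.

\begin{corollary}
Stabilizability is undecidable for $n=3$, one input and a constant matrix $B$, when $u_k$ is also allowed to depend on $\sigma(k)$.
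\end{corollary}

\begin{proof}
Given a planar system, consider the system $x_{k+1}=A_{\sigma(k)}x_k+B_{\sigma(k)}\zeta_k$, $\zeta_{k+1}=u_k$. If $\phi$ is a piecewise linear stabilizing feedback for the planar system, then $u_k=\phi(x_{k+1})$ is admissible and stabilizes the new one. Conversely, starting from $\zeta_0=0$, the sequence $\zeta_k$ of the new system is a controller for the planar one.
\end{proof}

\section{Simulation of register games}\label{sec:games}

The systems of Section~\ref{sec:undec} contract the memory at every machine step. To obtain sharp lower bounds with a margin, we need systems that preserve it for an exponentially long time. We therefore use matrices that are close to rotations.

\begin{definition}
A \emph{register game} has nodes $1,\ldots,S$, an initial node $q_0$, and a vector $y\in\mathbb Z^r$ of registers, initially zero. It has a finite set of instructions, each attached to a node. An instruction does one of the following:
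\begin{itemize}
\item it \emph{adds} a vector $a\in\mathbb Z^r$ to $y$ and moves to a specified node;
\item it \emph{tests} the condition $y_j=0$ and moves to a specified node;
\item it \emph{stops} with a reward $b\in\{0,1\}$, under the condition $y=0$.
\end{itemize}
An instruction is \emph{legal} if it is attached to the current node and its condition, if any, holds. A \emph{random} node has two instructions, which add zero and are drawn with positive rational probabilities $p_1,p_2$. At all other nodes a player chooses the instruction.

The game comes with positive integers $T$ and $R$, and we put $H=40T(R+2)$. A legal play that stops within $H$ steps pays its reward, and every other play pays $-R$. The game is \emph{won} if some strategy always stops legally within $T$ steps and has expected reward at least $3/4$. It is \emph{lost} if every strategy has expected payoff at most $1/4$.
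\end{definition}

Let $\Lambda$ be an integer that bounds $S$, $H$, the entries of the vectors $a$ in absolute value, and the denominators of the probabilities.

\begin{theorem}\label{thm:sim}
From a register game with $r\in\{1,2\}$ one can compute in polynomial time a number $\varepsilon$ and a single-input system in dimension $r+1$, with one mode per instruction. All numbers in the output have $O(\log\Lambda)$ bits. If the game is won, the system is strongly unstabilizable. If it is lost, the system is $(2,\varepsilon)$-stabilizable. If there are no random nodes, all $B_i$ vanish.
\end{theorem}

\begin{proof}
Let $h=\Lambda^{-C}$ for a large absolute integer constant $C$. In this proof, $O(h^j)$ denotes a quantity of norm at most $\Lambda^{C'}h^j$, where $C'$ is an absolute constant independent of $C$. Put
\[
\eta=h^3,\qquad\gamma=\eta/(20T),\qquad\varepsilon=\gamma/2 .
\]

\emph{The modes.} Let $\be_0,\ldots,\be_r$ be the standard basis, and identify $y$ with $\sum_{j\ge1}y_j\be_j$. Let $F_q$ be the rotation of the $(\be_0,\be_1)$ plane by the angle $2\arctan(q/(2S))$, and put $f_q=F_q\be_0$. The matrices $F_q$ are rational, and the sine of the angle between two distinct vectors $f_q$ is at least $2/(3S)$. Let $D=\operatorname{diag}(1,1-h^2,\ldots,1-h^2)$.

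For an instruction $i$ from $q$ to $q'$, where $q'=q_0$ for a stop, put $C_i=F_{q'}E_iDF_q^T$ with
\[
E_i=\begin{cases}
(I+\frac h2\Omega)(I-\frac h2\Omega)^{-1},\quad\Omega=a\be_0^T-\be_0a^T,&\text{if $i$ adds $a$},\\
I-\be_j\be_j^T&\text{if $i$ tests $y_j$},\\
\be_0\be_0^T&\text{if $i$ stops}.
\end{cases}
\]
In the first case $E_i$ is orthogonal and equals $I+h\Omega+O(h^2)$. Thus $\|C_i\|\le1$ for all $i$. Put $A_i=(1-\gamma)C_i$, multiplied by the further factor $1+\eta(b-\frac12)$ if $i$ stops with reward $b$. The two instructions of a random node, with targets $q_1$ and $q_2$, have input vectors $f_{q_1}/p_1$ and $-f_{q_2}/p_2$. All other $B_i$ are zero.

\emph{Uncontrolled trajectories.} Let $\omega$ be a legal play of at most $H$ steps, ending at the node $q$ with registers $y$. Let $\bar x_\omega$ be the result of applying its matrices $C_i$ to $f_{q_0}$. Then
\begin{equation}\label{eq:free}
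\bar x_\omega=F_q(\be_0+hy)+O(h^2)=f_q+O(h),\qquad\|\bar x_\omega\|=1-O(h^4).
\end{equation}
Indeed, a legal step sends $F_q(\be_0+hy)$ to the corresponding vector for the next position, up to $O(h^2)$. These errors add up, because $\|C_i\|\le1$. The squared norm decreases only through $D$, legal tests and legal stops. Each of these removes $O(h^4)$, which gives the second estimate. In particular, after a legal stop we have $\bar x_\omega=(1-O(h^4))f_{q_0}$.

If the instruction $i$ is illegal after $\omega$, then
\begin{equation}\label{eq:illegal}
\|C_i\bar x_\omega\|\le1-h^2/(8S^2).
\end{equation}
To see this, suppose first that $i$ is attached to a node $\tilde q\ne q$. Then $\bar x_\omega$ has a component of length at least $1/(2S)$ orthogonal to $f_{\tilde q}$, and $D$ reduces the squared norm by at least $h^2/(4S^2)$. Otherwise $i$ is a failed test or stop, and $E_i$ removes a coordinate of modulus at least $h/2$.

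\emph{A won game.} Consider the finite tree of plays of a winning strategy. We attach a vector $\ell_\omega$ to each vertex, working from the leaves. At a leaf, put $\ell_\omega=f_{q_0}$. If $\omega$ has a single child $\omega'$, reached by the instruction $i$, put $\ell_\omega=A_i^T\ell_{\omega'}$. At a random node with instructions $i_1,i_2$ and children $\omega_1,\omega_2$, put
\[
\ell_\omega=\pi_1A_{i_1}^T\ell_{\omega_1}+\pi_2A_{i_2}^T\ell_{\omega_2},\qquad
\pi_j\ \text{proportional to}\ \frac{p_j}{\ip{\ell_{\omega_j}}{f_{q_j}}},\qquad\pi_1+\pi_2=1 .
\]
By induction, $\ell_\omega$ is a convex combination of vectors $A^Tf_{q_0}$, where $A$ is the product of the matrices $A_i$ along a path from $\omega$ to a leaf. By \eqref{eq:free}, each such vector has inner product $1+O(h)$ with $f_q$, where $q$ is the node of $\omega$. So the weights are well defined, and $\pi_j=p_j(1+O(h))$.

The choice of weights gives $\sum_j\pi_j\ip{\ell_{\omega_j}}{B_{i_j}}=0$. Consequently, for every state $x$ and input $u$, some child $\omega'$ of $\omega$, reached by an instruction $i$, satisfies
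\[
\ip{\ell_{\omega'}}{A_ix+B_iu}\ge\ip{\ell_\omega}{x}.
\]

At the root, the weight of each leaf is its probability times $1+O(h)$, and the weights sum to one. A leaf of depth $k\le T$ and reward $b$ contributes $(1-\gamma)^k(1+\eta(b-\frac12))(1-O(h^4))$. Hence
\[
\ip{\ell_{\rm root}}{f_{q_0}}\ge1+\eta\bigl(\tfrac34-\tfrac12\bigr)-\gamma T-O(h^4)>1 .
\]
After a stop the state is a multiple of $f_{q_0}$. So from $cf_{q_0}$ with $c\ge1$, the switching signal can force a return to $c'f_{q_0}$ with $c'\ge c$, whatever the inputs. The system is strongly unstabilizable.

\emph{A lost game.} Let $W(\omega)\in[-R,1]$ be the optimal expected payoff after the legal play $\omega$. It is at most $1/4$ at the start. A legal choice of the player cannot increase it, and at a random node $W(\omega)=p_1W(\omega_1)+p_2W(\omega_2)$.

The controller applies $u=0$ until the first stop mode occurs. After each stop mode, legal or not, the state is $cf_{q_0}$ for some $c$. A new \emph{round} then begins, and it lasts until the next stop mode. By homogeneity we describe a round with $c=1$. Suppose that the modes of the round so far form a legal play $\omega$ of length $k<H$ that ends at a random node. Then the controller applies
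\[
u=(1-\gamma)^{k+1}\,p_1\,\eta\,\bigl(W(\omega)-W(\omega_1)\bigr).
\]
In every other situation it applies $u=0$. For either legal continuation $\omega_j$, the input contributes $(1-\gamma)^{k+1}\eta\,(W(\omega)-W(\omega_j))f_{q_j}$ to the state.

Write $\tilde x_k=(1-\gamma)^{-k}x_k$, counting $k$ from the start of the round. We have $f_{q_j}=\bar x_{\omega_j}+O(h)$ and $\eta h=h^4$. Therefore, along a legal play $\omega$ of length $k\le H$ that has not stopped,
\[
\tilde x_k=(1+\Theta)\bar x_\omega+O(h^4),\qquad\Theta=O(h^3),\qquad\Theta\le\eta\bigl(\tfrac14-W(\omega)\bigr).
\]
Here $\Theta$ is $\eta$ times the sum of the decrements of $W$ at the random steps. The last inequality holds because the decrements at the other steps are nonnegative. There are three cases.
\begin{itemize}
\item The round ends legally within $H$ steps, with reward $b$. Just before the stop, $W(\omega)\ge b$. So the final norm of $\tilde x$ is at most $(1+\eta(\frac14-b))(1+\eta(b-\frac12))+O(h^4)<1$.
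\item An illegal mode occurs within $H$ steps. By \eqref{eq:illegal}, the norm of $\tilde x$ is at most $1-h^2/(8S^2)+O(h^3)<1$ for the rest of the round.
\item There are $H$ legal steps without a stop. For the rest of the round, the norm of $\tilde x$ is at most
\[
(1+\eta(R+1))(1+\eta/2)\le e^{\eta(R+2)}=e^{\gamma H/2}\le(1-\varepsilon)^{-H}.
\]
\end{itemize}
Since $1-\gamma\le(1-\varepsilon)^2$, a completed round of length $k$ multiplies the norm of the state by at most $(1-\varepsilon)^k$ in every case. During a round we have $\|\tilde x_k\|\le1+O(h^3)$. The phase before the first round contributes an extra factor of at most $1+\eta/2$. Thus $\|x_k\|\le2(1-\varepsilon)^k\|x_0\|$ for all $k$.
\end{proof}

\section{The complexity of synthesis and analysis with a margin}\label{sec:complexity}

We use the following theorem of Goldwasser, Kalai and Rothblum~\cite{GKR}. \emph{Every language in {\rm P} has a public-coin interactive proof whose verifier runs in polynomial time and logarithmic space.} The verifier has one-way access to its coins and to the prover's messages. A constant number of repetitions makes both error probabilities at most $1/8$.

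\begin{lemma}\label{lem:games}
Let $\mathcal L$ be a language decidable in time $2^{O(|w|)}$. From a word $w$ one can compute in polynomial time a register game with $r=1$ and $\Lambda=2^{O(|w|)}$, which is won if $w\in\mathcal L$ and lost otherwise. The number of instructions depends only on $\mathcal L$. If $\mathcal L$ is decidable in linear space, the same holds with $r=2$ and no random nodes.
\end{lemma}

\begin{proof}
\emph{A counter machine.} Pad $w$ to length $2^{O(|w|)}$, so that the language lies in P, and apply the theorem above. The padded input can be simulated by storing a head position. We obtain a Turing machine that uses space $O(|w|)$ and time $2^{O(|w|)}$, with coin steps and with choice steps for the prover's messages. Its maximal acceptance probability is at least $7/8$ if $w\in\mathcal L$, and at most $1/8$ otherwise. In the linear space case we use a deterministic machine instead.

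Storing tape contents as integers~\cite{Minsky} gives an equivalent counter machine with a fixed number $J$ of counters. It starts with a code $N=2^{O(|w|)}$ of $w$ in the first counter and zero in the others. We arrange that every run clears the counters and halts within $T_0=2^{O(|w|)}$ steps.

Put $T=10T_0(N+T_0)$, $R=8T_0$ and $Z=N+H+1$. A register represents a vector $c\in\mathbb Z^J$ by the integer $\sum_jc_jZ^{j-1}$. The first instruction of the game adds $N$, and every later one changes each $c_j$ by at most one. So $|c_j|<Z$ during the first $H$ steps, and a register vanishes only if its vector does.

Increments, choices and coins are copied into the game. Acceptance and rejection become stops with rewards $1$ and $0$. At a conditional on the counter $i$, the player either claims $c_i=0$, or claims $c_i\ge1$ and decrements $c_i$. Let $I$ consist of all indices except $i$ in the first case, and of all indices in the second. The claim is true exactly when the resulting vector is a sum of unit vectors with indices in $I$. It is audited as follows.

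\emph{One register.} The claim is followed by a random node. With probability $1-1/R$ the computation continues. With probability $1/R$ the play moves to an audit node. There the player may repeatedly subtract unit vectors with indices in $I$, and may stop with reward $0$. A legal stop is possible only if the claim was true.

If $w\in\mathcal L$, let the player make true claims and follow an optimal strategy of the machine. Every play then stops legally within $T$ steps. An audit occurs with probability at most $T_0/R=1/8$, so the expected reward is at least $3/4$.

Conversely, a false claim has conditional expected payoff at most $-1+(1-1/R)<0$, and an audit never pays more than $0$. By backward induction, the value of the game at a configuration of the machine is at most the maximal acceptance probability from that configuration. So the game is lost if $w\notin\mathcal L$.

\emph{Two registers.} Now every claim is audited. The player may repeatedly move a unit vector with index in $I$ from the first register to the second, and must then pass a test of the first register. Next the player may repeatedly move any unit vector back, and must then pass a test of the second register. Passing both tests is possible only if the claim is true, and it restores the counters. For a true claim it takes at most $2(N+T_0)+2$ steps. So the game is won if the machine accepts, and lost otherwise.

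In both cases $\Lambda=Z^J+S$ is an admissible bound.
\end{proof}

\begin{theorem}\label{thm:exp}
The synthesis margin problem is EXPTIME-complete. There is an integer $m$ such that it remains so for $n=2$, one input, $m$ modes and $M=2$. For this restricted problem there is a constant $c>0$ such that every deterministic algorithm takes more than $2^{cL}$ steps on infinitely many instances, where $L$ is the size of the instance.
\end{theorem}

\begin{proof}
Membership is Proposition~\ref{prop:inexp}. By padding and the time hierarchy theorem~\cite{AB}, there is an EXPTIME-complete language that is decidable in time $2^{O(|w|)}$ but not in time $O(2^{|w|})$. Lemma~\ref{lem:games} and Theorem~\ref{thm:sim} reduce its complement to the restricted problem. The instances have size $L=O(\log\Lambda)=O(|w|)$, which gives the last statement.
\end{proof}

By Proposition~\ref{prop:inexp}, the optimal running time in the plane is therefore $2^{\Theta(L)}$.

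\begin{theorem}\label{thm:pspace}
The JSR margin problem is PSPACE-complete. It remains so for a fixed number of $3\times3$ matrices, and for two matrices of a fixed size. For arbitrarily many $2\times2$ matrices it is NP-hard.
\end{theorem}

\begin{proof}
Membership is Proposition~\ref{prop:inpspace}. Apply the second part of Lemma~\ref{lem:games} to a PSPACE-complete language decidable in linear space. Theorem~\ref{thm:sim} yields a fixed number of $3\times3$ matrices and no input. They satisfy $\rho\ge1$ if the game is won, and $\rho\le1-\varepsilon$ if it is lost.

To pass to two matrices, repeat some of the $A_i$ so that they are indexed by the binary words of a length $l$. Take one copy of $\mathbb R^3$ for each binary word $w$ of length less than $l$. For $b\in\{0,1\}$, let $\hat A_b$ map the copy $w$ identically to the copy $wb$ if $|w|<l-1$. If $|w|=l-1$, let it map the copy $w$ by $A_{wb}$ to the copy of the empty word. Along any product, one factor $A_i$ appears every $l$ steps, and all sequences of factors occur. So the pair has JSR $\rho^{1/l}$, and the margin $\varepsilon/l$ is valid.

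For the last statement we reduce from subset sum. The game has one register. The player adds or skips each given integer, subtracts the target, and stops with reward $1$. Take $T$ to be the length of a play and $R=1$, and apply Theorem~\ref{thm:sim}.
\end{proof}

\begin{corollary}\label{cor:cert}
\begin{enumerate}
\item[(i)] Suppose that every set of rational $3\times3$ matrices with $\rho\le1-\varepsilon$ has a certificate of stability that can be checked in polynomial time, of size polynomial in the size of the data and of $\varepsilon$. Then ${\rm NP}={\rm PSPACE}$.
\item[(ii)] Suppose that every $(2,\varepsilon)$-stabilizable rational planar system has a certificate of stabilizability of such size that can be checked in polynomial space. Then ${\rm PSPACE}={\rm EXPTIME}$.
\end{enumerate}
\end{corollary}

\begin{proof}
Guess the certificate in (i), and enumerate the certificates in (ii). Then apply Theorems~\ref{thm:pspace} and~\ref{thm:exp}.
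\end{proof}

\begin{remark}
Part (ii) covers path-complete graphs of polynomial size with quadratic Lyapunov functions, even when the inequalities are bilinear in the unknowns. Indeed, path-completeness and the feasibility of real polynomial inequalities~\cite{Canny} can both be decided in polynomial space.
\end{remark}

\section{Conclusions and future directions}\label{sec:conclusions}

Stabilization under arbitrary switching is undecidable in the smallest nontrivial setting, that of two states and one input. With a promised margin it requires exponential time in the same setting, and approximating the JSR is PSPACE-complete from dimension three on. Unless ${\rm PSPACE}={\rm EXPTIME}$, synthesis with a margin is thus strictly harder than analysis with a margin. These lower bounds concern margins that are exponentially small in the input size. They are consistent with the guarantees of~\cite{AJPR} at moderate accuracy.

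Our undecidability proof depends on the input, and it does not settle whether $\rho<1$ is decidable for $2\times2$ matrices. For such matrices we also leave a gap between NP-hardness and membership in PSPACE. We have not tried to minimize the number of modes, and we do not know whether two modes suffice in Theorem~\ref{thm:undec}. Finally, planar stabilizability when the controller observes the current mode is not covered by our constructions.

\end{document}
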